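\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{main}{Theorem}
\theoremstyle{definition}
\newtheorem{dfn}[theo]{Definition}
\newtheorem{cont}[theo]{Context}
\newtheorem{rem}[theo]{Remark}
\newtheorem*{nota}{Notation}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\cores}{cor}
\DeclareMathOperator{\divd}{div}
\DeclareMathOperator{\Spec}{Spec}

\title[Two cyclic algebras suffice]{Two cyclic algebras suffice for Brauer classes of odd order over $\overline{\F}_p(x,y)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
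Let $F$ be the rational function field in two variables over the algebraic closure of $\F_p$. We prove that every Brauer class of odd order over $F$ is represented by a tensor product of two cyclic algebras. For finitely many classes of order prime to $2p$, the same two cyclic extensions of $F$ can be used. We also prove that a division algebra of degree prime to $2p$ which ramifies only along lines is cyclic. As an application, we bound the number of cyclic algebras needed over a unirational surface, independently of the order of the class.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $F$ be the function field of a surface over an algebraically closed field $k$, and let $N$ be invertible in $k$. By the Merkurjev--Suslin theorem (\cite{MS82}), every class of order $N$ in the Brauer group $\Br(F)$ is a sum of classes of cyclic algebras. One would like to know how many summands are needed.

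Over a global field, one summand is enough. Over $F$, the index of a class equals its order by the work of de Jong and Lieblich (\cite{dJ04}, \cite{Lie08}), so there is no numerical reason to need more. Whether this is so is the cyclicity problem for surfaces (see \cite[\S\S 1--3]{ABGV11}). The answer is yes for $N=2,3$ (\cite{Art82}) and for $N=5$ (\cite{BV26}). For $F=k(x,y)$ in characteristic zero, it is also yes if the ramification curve has degree at most four (see \cite{VdB97}, \cite{KRTY06} and the references there).

For arbitrary classes, the best published bound known to us is due to Matzri: a class of order $\ell^t$, with $\ell$ prime, is a sum of $t(\ell-1)$ symbols of degree $\ell^t$ (\cite[Theorem 4.4]{Mat16}). This bound grows with the order. It leaves open a weak form of the cyclicity problem, namely whether some absolute number of cyclic algebras is enough.

In this paper, we answer this question for the classes of odd order over the rational function field $F=\overline{\F}_p(x,y)$.

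The argument has two parts. First, a class is determined by its residues, which are functions on a plane curve $C$. Over $\overline{\F}_p$, so many lines meet $C$ only in points of a fixed large finite field that a power of every residue is a product of linear forms. Subtracting one symbol therefore moves all ramification onto lines. Second, the classes ramified along lines are spanned by the translates of the symbol $(x,y)$ under a Heisenberg group. We write down an invariant of this group whose $N$th root splits $(x,y)$, and which then splits all translates as well.

The precise result is the following.

\begin{main}[\textbf{\ref{twoslots}}, \textbf{\ref{twocyclic}}]\label{main1}
Let $F=\overline{\F}_p(x,y)$, let $N$ be prime to $2p$, and let $\alpha_1,\ldots,\alpha_t\in\Br(F)$ be killed by $N$. Then there are $a,s\in F^\times$ and a multiple $M$ of $N$ with the same prime divisors such that
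\[\alpha_\nu=(a,h_\nu)_M+(s,h'_\nu)_M\qquad(\nu=1,\ldots,t)\]
for suitable $h_\nu,h'_\nu\in F^\times$.

Every class of odd order in $\Br(F)$ is represented by a tensor product of two cyclic algebras.
\end{main}

Theorem \ref{main1} falls short of a solution of the cyclicity problem itself. We obtain two summands instead of one, we have no bound for $M/N$, and we do not treat classes of even order. If the ramification lies on lines, the first two defects disappear:

\begin{main}[\textbf{\ref{linescyclic}}]\label{main2}
Let $N$ be prime to $2p$. Every central division algebra of period $N$ over $\overline{\F}_p(x,y)$ whose ramification locus in $\PP^2$ is a union of lines is cyclic of degree $N$. Any finite number of such algebras have a common cyclic maximal subfield.
\end{main}

There is no restriction here on the number or the position of the lines. Common cyclic splitting fields for arbitrary finite families are known over some two-dimensional fields of a more local nature (\cite{BG20}). Over $\mathbb{C}(x,y)$, four quaternion algebras need not have a common maximal subfield (\cite{CT19}).

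By taking norms, the bound passes to unirational surfaces:

\begin{main}[\textbf{\ref{unirational}}]\label{main3}
Let $E$ be a subfield of $\overline{\F}_p(x,y)$ of finite index $d$ that contains $\overline{\F}_p$. Then every class in $\Br(E)$ of order prime to $2p$ is a sum of at most $2d$ symbols.
\end{main}

Two ideas in the proofs have precedents. Completely split line sections serve as relations between points of a plane curve in Diem's index calculus (\cite{Die12}). We show that these relations have full rank by the fourth moment estimate that underlies Tao's algebraic regularity lemma (\cite{Tao15}). The identities of Section \ref{secmt} are in the spirit of the classical use of the Frobenius map to construct cycles on Fermat varieties (\cite{SK79}).

\vspace{.3cm}

\paragraph{\textbf{Structure of this paper.}} Section \ref{secsym} collects what we need about symbols and residues. In Section \ref{secmt}, we state the main theorem, construct the function $s$ and prove Theorem \ref{main2}. Section \ref{seclines} deals with line sections of plane curves and does not involve Brauer groups. The two parts are put together in Section \ref{secproof}. Section \ref{secapp} contains two variants, one of which is Theorem \ref{main3}.

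\begin{nota}
Throughout, $p$ is a prime, $k=\overline{\F}_p$, and $F$ is a rational function field in two variables over $k$. The letters $q$ and $Q$ denote powers of $p$, while $N$ and $M$ denote positive integers prime to $p$. Brauer groups are written additively.

Once generators $x,y$ of $F$ are chosen, we put $\A^2=\Spec k[x,y]\subset\PP^2$. An irreducible curve in $\A^2$ is \emph{vertical} if $x$ is constant on it. The non-vertical lines are the zero sets of the polynomials $y-\beta x-\gamma$; they are the lines whose closure avoids the point $\infty=[0:1:0]$. We use the same letter for such a line and for its polynomial.
\end{nota}

\section{Symbols and Residues}\label{secsym}

This section contains standard material, for which we refer to \cite{GS06}.

\subsection{Basic properties}

Fix primitive roots of unity $\zeta_N\in k$ with $\zeta_{MN}^M=\zeta_N$. For a field $E\supset k$ and $f,g\in E^\times$, the \emph{symbol} $(f,g)_N\in\Br(E)$ is the class of the cyclic algebra with generators $u,v$ and relations $u^N=f$, $v^N=g$, $vu=\zeta_Nuv$. We omit the index when $N$ is fixed.

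The symbol is bimultiplicative and antisymmetric, and $M\,(f,g)_{MN}=(f,g)_N$. It vanishes if one entry is an $N$th power, in particular if one entry lies in $k^\times$. For a finite separable extension $E'|E$, we have the projection formula
\begin{equation}\label{proj}
\cores_{E'|E}(f,g)=(f,N_{E'|E}\,g)\qquad(f\in E^\times,\ g\in E'^\times).
\end{equation}
For $f\in E^\times$, we set
\[\Sigma_E(f)=\{(f,g)_N\mid g\in E^\times\}.\]
This is a subgroup of $\Br(E)$ which depends only on $f$ modulo $N$th powers. If $E\subset E'$, then restriction maps $\Sigma_E(f)$ into $\Sigma_{E'}(f)$. In the situation of \eqref{proj}, corestriction maps $\Sigma_{E'}(f)$ into $\Sigma_E(f)$.

\subsection{Residues in the plane}

Let $C$ be an irreducible curve on a smooth model of $F$, with valuation $v$. A class $\alpha\in\Br(F)$ of order prime to $p$ has a residue $\partial_C\alpha\in k(C)^\times\otimes\Q/\Z$, which vanishes for almost all $C$. If $N\alpha=0$, the residue has the form $b\otimes\frac1N$. We normalize it by
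\begin{equation}\label{res}
\partial_C(f,g)_N=\bigl(g^{v(f)}f^{-v(g)}\bigr)\big|_C\otimes\tfrac1N .
\end{equation}
Constants can be ignored in this formula, because $k^\times$ is divisible.

\begin{lemma}\label{faddeev}
A class in $\Br(k(x,y))$ of order prime to $p$ is zero if its residues along all non-vertical curves in $\A^2$ vanish.
\end{lemma}

\begin{proof}
These curves are the closed points of the affine line over $k(x)$. By Faddeev's exact sequence (see \cite[Ch.~II, Appendix]{Ser97}), the class comes from $\Br(k(x))$, which is zero by Tsen's theorem.
\end{proof}

\begin{lemma}\label{span}
Let $\alpha\in\Br(k(x,y))$ be killed by $N$. Assume that every non-vertical curve in $\A^2$ along which $\alpha$ ramifies is a line. Then $\alpha$ is a $\Z$-linear combination of symbols $(y-\beta x-\gamma,\,x-\varepsilon)_N$ with $\beta,\gamma,\varepsilon\in k$.
\end{lemma}

\begin{proof}
A non-vertical line $\ell$ has function field $k(x)$, so $\partial_\ell\alpha=b_\ell(x)\otimes\frac1N$ with $b_\ell\in k(x)^\times$. By \eqref{res} and Lemma \ref{faddeev}, $\alpha=\sum_\ell(\ell,b_\ell(x))_N$, the sum being over the non-vertical lines along which $\alpha$ ramifies. Now factor each $b_\ell$.
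\end{proof}

\section{The Main Theorem}\label{secmt}

We can now formulate the main result.

\begin{theo}\label{twoslots}
Let $N$ be prime to $2p$, and let $\alpha_1,\ldots,\alpha_t\in\Br(F)$ be killed by $N$. Then there are $a,s\in F^\times$ and a multiple $M$ of $N$ with the same prime divisors such that each $\alpha_\nu$ has the form $(a,h_\nu)_M+(s,h'_\nu)_M$ with $h_\nu,h_\nu'\in F^\times$.
\end{theo}

The present section is devoted to the function $s$. The first summand is constructed in Sections \ref{seclines} and \ref{secproof}. All symbols in this section have degree $N$.

\subsection{Two identities}

Let $E=k(X,Y)$ with $X,Y$ algebraically independent.

\begin{lemma}\label{grid}
Put
\[G=\frac{Y^Q-Y}{X^Q-X},\qquad H=\frac{X^Q-X}{XY^Q-X^QY}=\frac{\prod_{\varepsilon\in\F_Q^\times}(X-\varepsilon)}{\prod_{\beta\in\F_Q}(Y-\beta X)}.\]
Then $Q\,(X,Y)=(G,H)$ in $\Br(E)$. Moreover, $(X-\varepsilon,Y-\gamma)\in\Sigma_E(G)$ for all $\varepsilon,\gamma\in\F_Q$.
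\end{lemma}

\begin{proof}
By Lemma \ref{faddeev}, it suffices to compare the residues along the non-vertical zeros and poles of $G$ and $H$. We compute those of $(G,H)$ by \eqref{res}.
\begin{itemize}
\item Along $Y=\beta X$ with $\beta\in\F_Q^\times$, the function $G$ is a unit and restricts to the constant $\beta$. The residue vanishes.
\item Along $Y=\gamma$ with $\gamma\in\F_Q^\times$, the function $H$ is a unit and restricts to the constant $-1/\gamma$. The residue vanishes.
\item Along $Y=0$, the orders of $G$ and $H$ are $1$ and $-1$. The product $GH=(Y^{Q-1}-1)/(XY^{Q-1}-X^Q)$ restricts to $X^{-Q}$, so the residue is $X^{-Q}\otimes\frac1N$.
\end{itemize}
These are also the residues of $Q\,(X,Y)$, which proves the identity.

As $Q$ is invertible modulo $N$, we get $(X,Y)\in\Sigma_E(G)$. The automorphisms $(X,Y)\mapsto(X-\varepsilon,Y-\gamma)$ fix $G$, and the last assertion follows.
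\end{proof}

The next lemma says that one may insert an extra factor into the slot. It is the only place where we use that $N$ is odd.

\begin{lemma}\label{twist}
Assume that $N$ is odd and $q\equiv1\bmod N$. Put
\[\sigma=\frac{X(X^q-X)}{Y^q-Y}.\]
Then $(X-\varepsilon,Y-\gamma)\in\Sigma_E(\sigma)$ for all $\varepsilon,\gamma\in\F_q$.
\end{lemma}

\begin{proof}
Let $j=(N+1)/2$ and $Q=q^j$, and put
\[e=1+q+\cdots+q^{j-1},\qquad T(w)=w+w^q+\cdots+w^{q^{j-1}}.\]
Then $e\equiv j\bmod N$, so $N$ divides $2e-1$. Consider the finite separable extension $E'=k(z,w)$ of $E$ defined by $z^e=X$ and $T(w)=Y$. Since $e(q-1)=Q-1$, we have
\[X(X^q-X)=z^{2e}(z^{Q-1}-1)=z^{2e-1}(z^Q-z),\qquad Y^q-Y=w^Q-w.\]
Thus $\sigma$ differs from $(z^Q-z)/(w^Q-w)$ by an $N$th power in $E'$. By Lemma \ref{grid},
\[(z-z_0,\,w-w_0)\in\Sigma_{E'}(\sigma)\qquad\text{for all }z_0,w_0\in\F_Q.\]

Corestrict first to $k(X,w)$ and then to $k(X,Y)$. Up to sign, the norm of $z-z_0$ in the first step is $X-z_0^e$, and the norm of $w-w_0$ in the second step is $Y-T(w_0)$. So \eqref{proj} gives
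\[(X-z_0^e,\,Y-T(w_0))\in\Sigma_E(\sigma).\]
The maps $z_0\mapsto z_0^e$ and $w_0\mapsto T(w_0)$ are the norm and the trace from $\F_Q$ to $\F_q$. Both are surjective.
\end{proof}

\subsection{Existence of the common slot}

For $F=k(x,y)$ and a power $q$ of $p$, define
\[g=\frac{y^q-y}{x^q-x},\qquad s_q=\frac{g^q-g}{x^q-x}.\]
The function $g$ is the slope of the line joining a point to its image under the Frobenius map.

\begin{theo}\label{lines}
Assume that $N$ is odd and $q\equiv1\bmod N$. Then
\[(y-\beta x-\gamma,\,x-\varepsilon)_N\in\Sigma_F(s_q)\qquad\text{for all }\beta,\gamma,\varepsilon\in\F_q.\]
\end{theo}

\begin{proof}
The automorphism $(x,y)\mapsto(x-\varepsilon,\,y-\beta x-\gamma)$ fixes $x^q-x$ and sends $g$ to $g-\beta$. Hence it fixes $s_q$, and it is enough to show that $(x,y)\in\Sigma_F(s_q)$. By Lemma \ref{grid},
\[q\,(x,y)=\sum_{\varepsilon\in\F_q^\times}(g,x-\varepsilon)-\sum_{\beta\in\F_q}(g,y-\beta x).\]
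As $q$ is invertible modulo $N$, it suffices to treat each summand on the right.

The field $F$ is algebraic over $k(x,g)$, so $x$ and $g$ are algebraically independent. For $X=x$, $Y=g$ and $Q=q$, the function $G$ of Lemma \ref{grid} is $s_q$. Therefore $(g,x-\varepsilon)\in\Sigma_F(s_q)$.

Now fix $\beta\in\F_q$, and put $X=g-\beta$ and $Y=y-\beta x$. Then
\[Y^q-Y=(y^q-y)-\beta(x^q-x)=X\,(x^q-x).\]
It follows that $F$ is algebraic over $k(X,Y)$, so that $X$ and $Y$ are algebraically independent. It also follows that
\[s_q=\frac{X^q-X}{x^q-x}=\frac{X(X^q-X)}{Y^q-Y}.\]
By Lemma \ref{twist}, $(g,y-\beta x)=(X+\beta,Y)$ lies in $\Sigma_F(s_q)$.
\end{proof}

\begin{cor}\label{linescyclic}
Let $N$ be prime to $2p$, and let $\alpha_1,\ldots,\alpha_t\in\Br(k(x,y))$ be killed by $N$ and ramified in $\A^2$ only along lines. Then there is a $q$ such that all $\alpha_\nu$ have the form $(s_q,h_\nu)_N$. If $\alpha_\nu$ has order $N$, its division algebra is cyclic of degree $N$ with maximal subfield $F(s_q^{1/N})$.
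\end{cor}

\begin{proof}
Write the $\alpha_\nu$ as in Lemma \ref{span}. Choose $q\equiv1\bmod N$ such that $\F_q$ contains the finitely many constants that occur, and apply Theorem \ref{lines}. The index of a class is a multiple of its order. So if $\alpha_\nu$ has order $N$, the cyclic algebra of degree $N$ that represents it is a division algebra.
\end{proof}

\section{Line sections of plane curves}\label{seclines}

We will show that, on a suitable plane model of a curve over $k$, the line sections generate all principal divisors up to torsion. In this section, ``line'' always means ``non-vertical line''.

\subsection{Choice of coordinates}

Let $C\subset\A^2$ be a reduced curve with irreducible components $C_1,\ldots,C_r$. A line is \emph{simply tangent to $C_i$} if it meets $C$ only in smooth points, with multiplicity two at one point of $C_i$ and transversally at all other points.

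\begin{dfn}\label{wp}
The curve $C$ is \emph{well placed} if the following holds:
\begin{enumerate}[(a)]
\item All singular points of $C$ are nodes.
\item The closure of $C$ meets the line at infinity only in the point $\infty$, and each $C_i$ has degree $n_i\geq5$.
\item For each $i$, some line is simply tangent to $C_i$.
\item The two tangents at each node are non-vertical and contain no other node.
\end{enumerate}
\end{dfn}

\begin{lemma}\label{coord}
Let $X$ be obtained from $\PP^2$ by a sequence of blow-ups of points. Let $D\subset X$ be a nonzero divisor with simple normal crossings, and let $S\subset X(k)$ be finite. Then there is an open subset $U\supset S$ that meets every component of $D$, and an isomorphism $U\cong\A^2$ under which $D\cap U$ is well placed.
\end{lemma}

\begin{proof}
Add to $S$ a point of each component of $D$. We first find an open set $U\cong\A^2$ containing $S$, by induction on the number of blow-ups (compare \cite[\S3.5]{Gro89}). For $X=\PP^2$, remove a line avoiding $S$. Now let $X\to X'$ be the blow-up of a point $O$, and let $U'\cong\A^2$ be an open subset of $X'$ containing $O$ and the image of $S$. Choose affine coordinates $\xi,\eta$ on $U'$ with origin $O$ such that the strict transform of $\{\xi=0\}$ avoids $S$. The complement of this strict transform in the preimage of $U'$ is $U=\Spec k[\xi,\eta/\xi]$.

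The curve $C=D\cap U$ satisfies (a). Choose a point $P_i\in C_i$ that is smooth on $C$, for each $i$. For general affine coordinates $x,y_0$ on $U$, the function $x$ is finite on $C$, separates the nodes, and is a local parameter at each $P_i$ and on both branches of each node. We claim that
\[y=y_0-\varphi(x)\]
does the rest, if $\varphi$ is a general polynomial of sufficiently large degree $d\geq5$.

At each place of $C_i$ at infinity, $x$ has a pole, and $y$ has a pole whose order is $d$ times as large. This gives (b).

The tangents at a node $O$ are non-vertical because $x$ is a local parameter on both branches. Let $O'$ be another node. A tangent at $O$ contains $O'$ if and only if $\varphi(x(O))$, $\varphi'(x(O))$ and $\varphi(x(O'))$ satisfy a certain affine equation in which the last term really occurs. A general $\varphi$ does not satisfy it. This gives (d).

In the old coordinates, the new tangent line at $P_i$ is a graph $y_0=\psi(x)$, where $\psi-\varphi$ has degree at most one. Here $\psi$ is a general member of the affine space $\Psi$ of polynomials of degree at most $d$ whose graph is tangent to $C_i$ at $P_i$. The coefficient of $(x-x(P_i))^2$ is unconstrained on $\Psi$, so the intersection multiplicity at $P_i$ is exactly two. Any other point $P$ of $C$ on the graph has $x(P)\neq x(P_i)$. For such $P$, the values $\psi(x(P))$ and $\psi'(x(P))$ are independent affine functions on $\Psi$. Hence passing through a given node is a condition of codimension at least one, and being tangent at a given smooth point is a condition of codimension at least two. A general $\psi$ therefore defines a simply tangent line, which gives (c).
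\end{proof}

\subsection{Monodromy}

\begin{cont}\label{cont}
Let $C$ be well placed and $n=\sum_i n_i$. By \ref{wp}(b), every line meets $C_i$ in $n_i$ points of $\A^2$, counted with multiplicity. Let $B$ be the variety of lines that meet $C$ in $n$ distinct points. Fix a map $a\mapsto i(a)$ on $\{1,\ldots,n\}$ that takes the value $i$ exactly $n_i$ times. Let $Z$ be the variety of tuples $(\ell,P_1,\ldots,P_n)$ such that
\[\ell\in B,\qquad \ell\cap C=\{P_1,\ldots,P_n\},\qquad P_a\in C_{i(a)},\]
and let $\pi_a:Z\to C_{i(a)}$ be the projections. The map $Z\to B$ is an \'etale torsor under $\Gamma=\prod_iS_{n_i}$.

Two distinct points determine their line. So for $a\neq b$, the map $(\pi_a,\pi_b)$ makes $Z$ a torsor over a dense open subset $W_{ab}$ of $C_{i(a)}\times C_{i(b)}$. Its group is the stabilizer $\Gamma_{ab}\subset\Gamma$ of $a$ and $b$, again a product of $r$ symmetric groups.
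\end{cont}

\begin{rem}\label{inertia}
Let $L$ be a line over an algebraically closed field $\Omega\supset k$ that is simply tangent to $C_l$, and let $O\in L$ be different from the point of tangency. Project the normalization of $C$ from $O$. The fibre over $L$ has one point of ramification index two, and all its other points are unramified. Each component contains an unramified point, so the projection is separable. Its inertia group at $L$ is generated by a transposition of two points of $C_l$. This is valid in characteristic two as well.
\end{rem}

\begin{lemma}\label{mono}
In Context \ref{cont}, the following holds:
\begin{enumerate}[(a)]
\item $Z$ is irreducible.
\item For $a\neq b$, let $Z_{ab}=\{(z,z')\in Z\times Z\mid\pi_b(z)=\pi_b(z')\}$. Then the generic fibre of $\pi_a\times\pi_a:Z_{ab}\to C_{i(a)}\times C_{i(a)}$ is a geometrically irreducible curve.
\item The generic fibre of each $\pi_a$ is a geometrically irreducible curve.
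\end{enumerate}
\end{lemma}

\begin{proof}
(a) The variety of lines in $B$ with two distinct marked points on $C_l$ is open in $C_l\times C_l$, hence irreducible. So the monodromy group of $Z\to B$ is doubly transitive on the points lying on $C_l$. By \ref{wp}(c) and Remark \ref{inertia}, applied with $O\notin C$, it contains a transposition in the factor $S_{n_l}$. It therefore contains this whole factor, for every $l$.

(b) Write $i=i(a)$ and $j=i(b)$. Let $\Omega$ be an algebraic closure of the function field of $C_i\times C_i$, and let $(R_1,R_2)$ be the generic point. The fibre over $(R_1,R_2)$ is a torsor under $\Gamma_{ab}\times\Gamma_{ab}$ over a dense open subset of $C_{j,\Omega}$. It is the product of the pull-backs of $Z\to W_{ab}$ under $R\mapsto(R_1,R)$ and $R\mapsto(R_2,R)$. We have to show that its monodromy group $H$ is all of $\Gamma_{ab}\times\Gamma_{ab}$.

The group $H$ is normal in the monodromy group $H'$ of the torsor $Z_{ab}$ over an open subset of $C_i\times C_i\times C_j$. By (a), $H'$ surjects onto both factors $\Gamma_{ab}$. So it suffices to show that for each $l$, the group $H$ contains an element $(\tau,1)$ with $\tau$ a transposition in the $l$th factor of $\Gamma_{ab}$. Indeed, conjugation by $H'$ then gives $\Gamma_{ab}\times1\subset H$, and $1\times\Gamma_{ab}\subset H$ follows by symmetry.

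Let $L$ be the tangent line at a generic point of $C_l$. Being simply tangent is an open condition on the point of tangency, so $L$ is simply tangent to $C_l$ by \ref{wp}(c). The line $L$ is not defined over $k$, so it contains at most one $k$-rational point. It meets each component of $C$ transversally in at least three points. Hence there are two distinct transversal points of $L\cap C$, the first on $C_i$ and the second on $C_j$, neither of which is $k$-rational. These are generic points of their curves. After applying an isomorphism of fields, we may assume that the first is $R_1$, and that $L$ and the second point $R$ are defined over the algebraic closure of $k(R_1)$ in $\Omega$.

The projection of $C_j$ from $R_1$ is \'etale at $R$. By Remark \ref{inertia}, the inertia group of the first pull-back at $R$ is thus generated by a transposition $\tau$ in the $l$th factor. On the other hand, $(R_2,R)$ is a generic point of $C_i\times C_j$, so it lies in $W_{ab}$. The second pull-back is therefore unramified at $R$, and $(\tau,1)\in H$.

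(c) The fibre of $\pi_a$ over $R_1$ is the first of the two pull-backs in (b), which we have just seen to be connected.
\end{proof}

\subsection{Completely split lines}

Let $\tilde C$ be the normalization of the affine curve $C$, with components $\tilde C_i$. For a line $\ell$, we write $\ell\cdot C$ for the divisor of the polynomial $\ell$ on $\tilde C$. Functions on $\tilde C(k)$ are extended linearly to divisors.

\begin{prop}\label{abel}
Let $C$ be well placed, and let $\lambda:\tilde C(k)\to\Q$ be a function such that $\lambda(\ell\cdot C)$ has the same value for all lines $\ell$. Then $\lambda$ is constant on each $\tilde C_i$.
\end{prop}

\begin{proof}
\emph{Step 1: Counting points.} By Lemma \ref{mono}(c), there is a finite set $T\subset C(k)$ containing the nodes such that all fibres of the maps $\pi_a$ over points outside $T$ are irreducible curves. Remove from $Z$ the tuples whose line meets $T$. This deletes only finitely many points from each of these fibres, and it does not affect Lemma \ref{mono}(b).

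Let $\F_Q$ be a field over which the $C_i$ and the points of $T$ are defined. All implied constants below are independent of $Q$ and $\lambda$. Put $X_i=(C_i\setminus T)(\F_Q)$. For $a\neq b$, consider the matrix
\[K_{ab}(P,P')=\#\{z\in Z(\F_Q)\mid\pi_a(z)=P,\ \pi_b(z)=P'\}\qquad(P\in X_{i(a)},\ P'\in X_{i(b)}).\]
Its entries are at most $n!$.

We use the Lang--Weil estimate (\cite{LW54}): in a fixed algebraic family of curves, each geometrically irreducible member defined over $\F_Q$ has $Q+O(Q^{1/2})$ rational points. It gives $\#X_i=Q+O(Q^{1/2})$ and
\begin{equation}\label{one}
\#\pi_a^{-1}(P)(\F_Q)=\sum_{P'}K_{ab}(P,P')=Q+O(Q^{1/2})\qquad\text{for all }P\in X_{i(a)}.
\end{equation}
By Lemma \ref{mono}(b), it also gives
\begin{equation}\label{two}
\sum_{P'}K_{ab}(P_1,P')\,K_{ab}(P_2,P')=Q+O(Q^{1/2})
\end{equation}
for all pairs $(P_1,P_2)$ outside a fixed proper closed subset of $C_{i(a)}\times C_{i(a)}$, hence for all but $O(Q)$ pairs.

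Let $E_{ab}$ be the matrix with entries $K_{ab}(P,P')-1$. By \eqref{one} and \eqref{two}, the entries of $E_{ab}E_{ab}^{\,t}$ are $O(Q^{1/2})$, apart from $O(Q)$ entries which are $O(Q)$. The sum of their squares is therefore $O(Q^3)$. This sum bounds the fourth power of the operator norm of $E_{ab}$, so
\begin{equation}\label{op}
\|E_{ab}\|=O(Q^{3/4}).
\end{equation}

\emph{Step 2: The points outside $T$.} Define $f$ on $\bigcup_iX_i$ by subtracting from $\lambda|_{X_i}$ its mean value, and put $\|f\|^2=\sum_Pf(P)^2$. By assumption, $\sum_af(\pi_a(z))$ has the same value $c$ for all $z\in Z(\F_Q)$.

Sum this equation over $z$. Since $f$ has mean zero on each $X_i$, \eqref{one} and the Cauchy--Schwarz inequality give
\[c\cdot\#Z(\F_Q)=O\Bigl(Q^{1/2}\sum_P|f(P)|\Bigr)=O(Q\|f\|).\]
As $\#Z(\F_Q)=Q^2+O(Q^{3/2})$, we obtain $c^2\cdot\#Z(\F_Q)=O(\|f\|^2)$ for large $Q$.

Now sum the square of the equation over $z$:
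\[c^2\cdot\#Z(\F_Q)=\sum_a\sum_zf(\pi_a(z))^2+\sum_{a\neq b}\sum_{P,P'}f(P)K_{ab}(P,P')f(P').\]
By \eqref{one}, the first term is at least $(Q-O(Q^{1/2}))\|f\|^2$. In the second term we may replace $K_{ab}$ by $E_{ab}$, because $f$ has mean zero. By \eqref{op}, that term is $O(Q^{3/4}\|f\|^2)$. Altogether,
\[\bigl(Q-O(Q^{3/4})\bigr)\|f\|^2\leq O(\|f\|^2),\]
so $f=0$ for large $Q$. Any two points of $C(k)$ are rational over arbitrarily large finite fields. Hence $\lambda$ is constant on each $C_i\setminus T$.

\emph{Step 3: The points of $T$.} The degree of $\ell\cdot C$ on $\tilde C_i$ does not depend on $\ell$. We may therefore subtract a constant from $\lambda$ on each $\tilde C_i$ and assume that $\lambda$ vanishes outside $T$. A line avoiding $T$ then shows that $\lambda(\ell\cdot C)=0$ for all $\ell$.

If $P\in T$ is a smooth point, a general line through $P$ contains no other point of $T$, so $\lambda(P)=0$. Finally, let $P',P''\in\tilde C$ be the two points over a node. A general line through the node gives $\lambda(P')+\lambda(P'')=0$. By \ref{wp}(d), the tangent to the branch $P'$ gives $\mu\lambda(P')+\lambda(P'')=0$ for some $\mu\geq2$. Thus $\lambda(P')=\lambda(P'')=0$.
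\end{proof}

\begin{cor}\label{linear}
Let $C$ be well placed, and let $b_i\in k(C_i)^\times$ be functions without zeros or poles at the places at infinity. Then there are an integer $m\geq1$ and a product $h$ of integral powers of lines such that $h|_{C_i}\in k^\times b_i^m$ for all $i$.
\end{cor}

\begin{proof}
The divisor $\delta=\sum_i\divd(b_i)$ is supported on $\tilde C$ and has degree zero on each $\tilde C_i$. By Proposition \ref{abel}, every $\Q$-linear form on divisors that vanishes on all differences $\ell\cdot C-\ell'\cdot C$ also vanishes on $\delta$. So $\delta$ lies in the $\Q$-span of these differences. In other words,
\[m\delta=\sum_\ell m_\ell\;\ell\cdot C,\qquad\sum_\ell m_\ell=0,\]
with integers $m\geq1$ and $m_\ell$, almost all zero.

Put $h=\prod_\ell\ell^{m_\ell}$. Since $\sum m_\ell=0$ and no line passes through $\infty$, the function $h$ is a unit at $\infty$. By \ref{wp}(b), $h|_{C_i}/b_i^m$ has no zeros or poles on the complete normalization of $C_i$. It is therefore constant.
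\end{proof}

\section{Proof of the Main Theorem}\label{secproof}

It remains to move the ramification of the given classes onto lines.

\begin{proof}[Proof of Theorem \ref{twoslots}]
Choose a nonempty curve in $\PP^2$ outside which all $\alpha_\nu$ are unramified. Blow up points until its reduced total transform $D$ has simple normal crossings. Let $D_1,\ldots,D_r$ be the components of $D$, and write
\[\partial_{D_i}\alpha_\nu=b_{\nu,i}\otimes\tfrac1N,\qquad b_{\nu,i}\in k(D_i)^\times.\]
Apply Lemma \ref{coord} to the set $S$ of all zeros and poles of the $b_{\nu,i}$. We obtain new generators $x,y$ of $F$ and a well placed curve $C\subset\A^2$ with components $C_i=D_i\cap\A^2$. The $\alpha_\nu$ are unramified along all other curves in $\A^2$, and the $b_{\nu,i}$ have no zeros or poles at infinity.

By Corollary \ref{linear}, there are products $g_\nu$ of powers of lines with $g_\nu|_{C_i}\in k^\times b_{\nu,i}^m$ for all $i$. Replacing the $g_\nu$ by suitable powers, we may take the same $m$ for all $\nu$. Write $m=m_1m_2$, where $m_2$ is prime to $N$ and every prime divisor of $m_1$ divides $N$. Choose $m_3$ with $m_2m_3\equiv1\bmod N$, and set
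\[M=Nm_1,\qquad h_\nu=g_\nu^{m_3}.\]

Let $a\in k[x,y]$ be a reduced equation of $C$. No $C_i$ is a line, so $h_\nu$ is a unit along $C_i$. By \eqref{res},
\[\partial_{C_i}(a,h_\nu)_M=b_{\nu,i}\otimes\frac{m_1m_2m_3}{Nm_1}=b_{\nu,i}\otimes\frac1N=\partial_{C_i}\alpha_\nu.\]
Hence $\alpha_\nu-(a,h_\nu)_M$ ramifies in $\A^2$ only along the lines occurring in $h_\nu$. This class is killed by $M$, and $M$ is prime to $2p$. By Corollary \ref{linescyclic}, there is a single $s=s_q$ such that $\alpha_\nu-(a,h_\nu)_M=(s,h'_\nu)_M$ for all $\nu$.
\end{proof}

\begin{cor}\label{twocyclic}
Every class of odd order in $\Br(F)$ is represented by a tensor product of two cyclic algebras.
\end{cor}

\begin{proof}
Write the class as $\alpha+\alpha'$, where the order of $\alpha$ is prime to $2p$ and the order of $\alpha'$ is a power of $p$. By Theorem \ref{twoslots}, $\alpha$ is represented by a product of two cyclic algebras of degree prime to $p$. By a theorem of Albert (\cite[Ch.~VII]{Alb61}), $\alpha'$ is represented by a cyclic algebra of $p$-power degree. A tensor product of cyclic algebras of coprime degrees is cyclic, so this last algebra can be absorbed into one of the other two.
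\end{proof}

\section{Modifications and Applications}\label{secapp}

We give two variants of the main theorem. The first concerns the degree of the symbols, the second the surface.

\subsection{The degree of the symbols}

The factor $M/N$ in Theorem \ref{twoslots} comes only from the exponent $m$ in Corollary \ref{linear}. We do not know whether one can always take $m=1$. If so, every class of order $N$ prime to $2p$ would be a sum of two symbols of degree $N$. For a fixed element of $K_2(F)$, only finitely many primes can cause a problem:

\begin{theo}\label{almostall}
Let $f_1,f'_1,\ldots,f_t,f'_t\in F^\times$. There is an integer $m\geq1$ such that for every $N$ prime to $2pm$, the class $\sum_\nu(f_\nu,f'_\nu)_N$ is a sum of two symbols of degree $N$.
\end{theo}

\begin{proof}
In the proof of Theorem \ref{twoslots}, start from a curve containing the divisors of all $f_\nu$ and $f'_\nu$. By \eqref{res}, the residues of the given class have the form $b_i\otimes\frac1N$ with functions $b_i$ that do not depend on $N$. So the coordinates, the curve $C$ and the integer $m$ can be chosen independently of $N$. If $N$ is prime to $m$, then $m_1=1$ and $M=N$.
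\end{proof}

\subsection{Unirational surfaces}

\begin{theo}\label{unirational}
Let $k\subset E\subset F$ be a subfield with $[F:E]=d<\infty$. Then every class $\alpha\in\Br(E)$ of order prime to $2p$ is a sum of at most $2d$ symbols.
\end{theo}

\begin{proof}
For every field $E'\supset k$ and every $M$ prime to $p$, the Merkurjev--Suslin theorem identifies $K_2(E')/M$ with the $M$-torsion of $\Br(E')$. Since $(f,g)_N=\ell\,(f,g)_{\ell N}$, the $\ell$-primary part of $\Br(E)$ is divisible for each prime $\ell\neq p$. So $\alpha=d\alpha'$ for some $\alpha'$ of order prime to $2p$.

By Theorem \ref{twoslots}, the restriction of $\alpha'$ to $F$ is a sum of two symbols of some degree $M$ that kills $\alpha'$. The norm map $K_2(F)/M\to K_2(E)/M$ sends this restriction to $d\alpha'=\alpha$. By the theorem of Rosset and Tate (\cite{RT83}), the norm of a symbol under an extension of degree $d$ is a sum of at most $d$ symbols.
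\end{proof}

\end{document}
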